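\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Interacting particles in a disordered wire]{Localization at all energies for interacting particles in a continuous disordered wire}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ particles on the real line, or in a wire of bounded cross-section, subject to an alloy-type random potential and a bounded pair interaction of finite range. We prove that the spectrum is pure point with exponentially decaying eigenfunctions, and that dynamical localization holds in every bounded energy range. The disorder may be arbitrarily weak and the interaction arbitrarily strong. No transfer matrices are used. The main step shows that an arbitrarily small periodic change of the one-body potential opens a gap in the $N$-body spectrum at any given energy.
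\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma=\R\times\Omega$ be a wire with bounded open cross-section $\Omega\subset\R^{d-1}$, or let $\Sigma=\R$. Denote its points by $(s,\xi)$. Our subject is the $N$-particle operator
\begin{equation}\label{1.1}
H_\omega=\sum_{j=1}^N\big(-\Delta_j+V_0(s_j,\xi_j)\big)+\sum_{i<j}U(s_i-s_j,\xi_i,\xi_j)+\sum_{n\in\Z}\omega_n\rho_n,
\qquad \rho_n=\sum_{j=1}^Nu(s_j-n,\xi_j),
\end{equation}
on $L^2(\Sigma^N)$, with Dirichlet boundary conditions. The functions $V_0,U,u$ are real and bounded, $V_0$ is $1$-periodic in $s$, and $U$ vanishes for large $|s|$. The function $u$ is positive on $J\times\Omega$, where $J$ is a bounded open interval. It vanishes elsewhere and satisfies the covering condition $\sum_nu(s-n,\xi)\ge1$. The couplings $\omega_n$ are IID, with a bounded density of compact support.

For one particle on the line, localization at all energies is classical; see \cite{DSS,HSS} for continuum models. With an interaction, the particles may bind and travel together. Dorokhov \cite{D} and Shepelyansky \cite{Sh} argued that such a cluster can travel much farther than a single particle, and the question is whether it is always localized in the end.

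The rigorous theory begins with Chulaevsky--Suhov \cite{CS} and Aizenman--Warzel \cite{AW}, on the lattice. Continuum versions are due to Chulaevsky--Boutet de Monvel--Suhov \cite{CBS}, Klein--Nguyen \cite{KN}, Fauser--Warzel \cite{FW} and Ekanga \cite{E}. These results require large disorder, energies near the bottom of the spectrum, or an interaction that is small in terms of the disorder. In a wire there is a difficulty already for $N=1$, because the transfer matrices are infinite dimensional. The all-energy problem on a continuous strip is discussed in \cite{Bo}, and results such as \cite{KS,ACNT} concern the bottom of the spectrum.

We remove these restrictions for \eqref{1.1}. For every $N$, the operator $H_\omega$ almost surely has a complete set of exponentially decaying eigenfunctions, and it is dynamically localized below any given energy (Theorem \ref{T}). When $U$ is symmetric, the same follows for bosons and fermions by restriction. The proof gives no explicit localization length and no uniformity in $N$, and it does not cover singular laws such as the Bernoulli law.

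The induction on $N$, the use of the Hausdorff distance and the rescaling inequality follow \cite{AW,FW}. To start the rescaling we use a device of Bourgain \cite{B}, introduced for one particle on a lattice strip: one waits for a rare stretch of potential which acts as a barrier, and controls the rest of the sample by a bound that does not depend on the volume. The barriers in \cite{B} come from separation of variables, which the interaction rules out. Ours are periodic stretches whose $N$-body spectrum has a gap at the given energy.

Producing this gap is the new part of the argument. In scalar problems on the line, gaps are opened by small perturbations of long period (see for instance \cite{A}). Here the relevant first order matrix elements may vanish, and we argue by minimality instead. Take a periodic potential with the least possible number of propagating channels. A defect in this medium cannot reflect, since a sparse array of reflecting defects would have fewer channels. By analyticity, an infinitely strong defect does not reflect either. This is absurd unless there are no channels.

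\section{Use of spectral averaging}

For $x\in\R^N$ write $|x|=\max|x_j|$ and $\diam x=\max x-\min x$, where $\max x$ and $\min x$ are the extreme coordinates. For $x\in\Z^N$, the \emph{cell} $x$ is the set $\{x_j\le s_j<x_j+1,\ 1\le j\le N\}$, and $\chi_x$ is its indicator. A \emph{box} is a set $\Lambda=\prod_j(I_j\times\Omega)$ with bounded open intervals $I_j$. The box $\Lambda_r(x)$ has $I_j=(x_j-r,x_j+r)$. With $H_\Lambda$ the Dirichlet restriction, put
$$
G_\Lambda=(H_\Lambda-E)^{-1},\qquad g_\Lambda(x,y)=g_\Lambda(x,y;E)=\|\chi_xG_\Lambda\chi_y\|.
$$

Since we will condition on the presence of barriers, we treat a class of laws at once. Let $\cS=(\cS_n)_{n\in\Z}$ be a periodic sequence of bounded sets of positive measure in $\R$. Removing null sets, we assume that each point of $\cS_n$ is a density point. The class $\mathcal P(\cS,D)$ consists of the laws under which the $\omega_n$ are independent, with densities
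$$
D^{-1}1_{\cS_n}\le f_n\le D\,1_{[-D,D]}.
$$
The IID law belongs to such a class. Constants $c,C>0$ may depend on $N,\Omega,V_0,U,u$, the class, and an arbitrary energy bound $E_*$. They do not depend on the box or on the law within the class. Unless stated otherwise, $|E|\le E_*$.

We use three standard deterministic facts (cf.\ \cite{St2}). First, heat kernel domination gives
\begin{equation}\label{2.1}
\Tr\chi_x1_{(-\infty,E_*]}(H_\Lambda)\le C.
\end{equation}
Second, we have the Combes--Thomas bound $\|\chi_x(H-E)^{-1}\chi_y\|\le C_\delta e^{-c_\delta|x-y|}$ when $E\le E_*$ and $\dist(E,\sigma(H))\ge\delta$.

Third, let $\theta(s_1,\dots,s_N)$ be a cutoff with bounded $C^2$ norm, equal to $1$ on the cell $x$. Let $\partial\theta$ be the set of cells where $\nabla\theta$ does not vanish identically. Suppose that $(H_\Lambda-E)\psi=f$, where $\Lambda$ may be unbounded. Let $H'$ be an operator of the same type, possibly with another domain or other couplings, such that $H'\theta\psi=H_\Lambda\theta\psi$. Then $\theta\psi=(H'-E)^{-1}(\theta f+[H',\theta]\psi)$, and Caccioppoli's inequality yields
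\begin{equation}\label{2.2}
\|\chi_x\psi\|\le\|(H'-E)^{-1}\|\,\|\theta f\|+C\sum_{z\in\partial\theta}\|\chi_x(H'-E)^{-1}\chi_z\|\sum_{|z'-z|\le1}\big(\|\chi_{z'}\psi\|+\|\chi_{z'}f\|\big).
\end{equation}

Part (i) of the next lemma is a Wegner estimate. Bounds like (ii) are known from \cite{AENSS,FW}; we give a short proof adapted to our setting.

\begin{lemma}\label{L1}
{\rm(i)} Let $\Lambda\subset\Lambda_r(x)$ be a box, $r\ge1$, and let $B$ be a set of at most $Cr$ sites with $\sum_{n\in B}\rho_n\ge1$ on $\Lambda$. Then, conditionally on $(\omega_n)_{n\notin B}$,
$$
\PP\big[\dist(E,\sigma(H_\Lambda))\le\kappa\big]\le Cr^{N+1}\kappa\qquad(0<\kappa<1).
$$
{\rm(ii)} For all boxes and all $x,y$, we have $\E\,g_\Lambda(x,y)^{1/2}\le C$.
\end{lemma}

\begin{proof}
(i) By \eqref{2.1}, only the lowest $Cr^N$ eigenvalues matter. Each is nondecreasing in every $\omega_n$, and grows by at least $t$ if $t>0$ is added to all $\omega_n$, $n\in B$. By Stollmann's lemma \cite{St1}, a function with these properties falls in a given interval $I$ with probability at most $D|B||I|$.

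(ii) The number $m=\max_{x,y}\E\,g_\Lambda(x,y)^{1/2}$ is finite by (i). Let $\theta_x$ be a cutoff equal to $1$ on the cell $x$ and supported in $\Lambda_2(x)$. Let $P_x$ be the spectral projection on $[0,\varepsilon^{-2}]$ of the Dirichlet Laplacian in $\Lambda_2(x)$. It has finite rank, and $\|(1-P_x)\theta_x\psi\|\le\varepsilon\|\nabla(\theta_x\psi)\|$. Using Caccioppoli's inequality at $x$ and then at $y$,
\begin{equation}\label{2.3}
g_\Lambda(x,y)\le\|P_x\theta_xG_\Lambda\theta_yP_y\|+C\varepsilon\Big(1+\sum_{|x'-x|,|y'-y|\le2}g_\Lambda(x',y')\Big).
\end{equation}
Choose $B$ of bounded cardinality such that $\rho=\sum_{n\in B}\rho_n\ge1$ on $\Lambda_2(x)\cup\Lambda_2(y)$. With $K=\sqrt\rho\,G_\Lambda\sqrt\rho$,
$$
\sqrt\rho\,(H_\Lambda+t\rho-E)^{-1}\sqrt\rho=K(1+tK)^{-1}.
$$
As a function of $t$, a diagonal matrix element of the right side in a unit vector is the Cauchy transform of a positive measure of mass at most $1$. By Boole's inequality, its modulus exceeds $A$ on a set of measure at most $2/A$. Polarize, and integrate over the lines with direction $(1,\dots,1)$ in $\R^B$. Then the first term on the right of \eqref{2.3} has moment of order $1/2$ at most $C_\varepsilon$. Thus $m\le C_\varepsilon+C\varepsilon^{1/2}(1+m)$, and we take $\varepsilon$ small.
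\end{proof}

\section{Separated clusters}

Call an event \emph{negligible at scale $r$} if its probability is at most $Ce^{-cr/\log r}$. We prove the following statement by induction on $N\ge1$.

\smallskip
\noindent$(\mathrm L_N)$\quad\emph{For every class and every $E_*$, the event $g_\Lambda(x,y;E)>e^{-cr}$ is negligible at scale $r$, uniformly in $\Lambda$, $|E|\le E_*$ and $|x-y|\ge r\ge3$.}
\smallskip

We first pass from one energy to all non-resonant energies, in the spirit of \cite{ETV}.

\begin{lemma}\label{L2}
Assume $(\mathrm L_n)$. Let $\Lambda$ be an $n$-particle box and $|x-y|\ge r$. Outside an event negligible at scale $r$, we have $g_\Lambda(x,y;E)\le e^{-cr}$ for every $E\le E_*$ with $\dist(E,\sigma(H_\Lambda))\ge\kappa=e^{-cr/\log r}$.
\end{lemma}

\begin{proof}
Take $E_*$ so large that the Combes--Thomas bound covers $E<-E_*$. Let $c_0$ be the constant in $(\mathrm L_n)$ for the bound $E_*+1$, and put $\kappa_0=e^{-c_0r/(2\log r)}$. By Fubini and Chebyshev, outside a negligible event the set
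$$
\{|E|\le E_*+1:\ g_\Lambda(x,y;E)>e^{-c_0r}\}
$$
has measure at most $\kappa_0/2$. Suppose that $\dist(E,\sigma(H_\Lambda))\ge\kappa_0$. In the disc of radius $\kappa_0/2$ about $E$, the matrix elements of $\chi_xG_\Lambda\chi_y$ are holomorphic and bounded by $2/\kappa_0$. They are at most $e^{-c_0r}$ on at least half of the real diameter. By the two-constants theorem and Beurling's projection theorem \cite{GM}, they are at most $2\kappa_0^{-1}e^{-\gamma c_0r}$ at the centre, with an absolute $\gamma>0$. Since $\log(1/\kappa_0)=o(r)$, the lemma follows.
\end{proof}

\emph{From here through Lemma \ref{L10}, we assume $(\mathrm L_n)$ for all $n<N$.} For $N=1$ nothing is assumed.

\begin{lemma}\label{L3}
Let $r$ be large, $\diam x\ge3Nr$, and let $\Lambda'\subset\Lambda_r(x)$ be a box. Outside an event negligible at scale $r$,
\begin{equation}\label{3.1}
\|G_{\Lambda'}\|\le e^r\qquad\text{and}\qquad g_{\Lambda'}(x,z)\le e^{-cr}\ \text{ for }|z-x|\ge r/2.
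\end{equation}
This remains true if $\omega$ is replaced by the $\ell$-periodic extension of $(\omega_0,\dots,\omega_{\ell-1})$, where $\ell\ge10Nr$ is a multiple of the period of $\cS$.
\end{lemma}

\begin{proof}
Order the points $x_j$ and cut at every gap of length at least $3r$. This gives at least two clusters, each of diameter less than $3Nr$. They do not interact in $\Lambda'$. So $H_{\Lambda'}=\sum_aH_a$, where $H_a$ acts on the particles of cluster $a$, in a box $\Lambda'_a$.

If $|z-x|\ge r/2$, then $|z_a-x_a|\ge r/2$ for some $a$. Diagonalizing the other clusters,
$$
g_{\Lambda'}(x,z;E)\le\sup_eg_{\Lambda'_a}(x_a,z_a;E-e),
$$
where $e$ runs over the spectrum of $\sum_{a'\ne a}H_{a'}$. Here $E-e\le E_*+C$ and $\dist(E-e,\sigma(H_a))\ge\dist(E,\sigma(H_{\Lambda'}))$. Apply Lemma \ref{L2} to each of the polynomially many pairs $(a,z_a)$, and Lemma \ref{L1}(i) to $\Lambda'$. This gives \eqref{3.1}.

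Independence between different clusters was not used. In the periodic case each cluster sees less than one period, so its couplings still have a law of the class. The proof of Lemma \ref{L1}(i) also applies, with sites taken modulo $\ell$.
\end{proof}

Let now $\Lambda$ be any box and $\min(\diam x,|x-y|)\ge r\ge3$. Apply \eqref{2.2} with the box $\Lambda\cap\Lambda_{r'}(x)$, where $r'=[r/3N]$. Bound the first factors by Lemma \ref{L3} and the second factors by Lemma \ref{L1}(ii). Then
\begin{equation}\label{3.2}
\text{the event }g_\Lambda(x,y)>e^{-cr}\text{ is negligible at scale }r.
\end{equation}
By Cauchy--Schwarz and Lemma \ref{L1}(ii), it follows that
\begin{equation}\label{3.3}
\E\,g_\Lambda(x,y)^q\le C\exp\big(-cr\min(q,1/\log r)\big)\qquad(0<q\le1/4).
\end{equation}

Next we find a periodic medium in which only the full cluster can propagate at energy $E$. A \emph{word} is a bounded real sequence $v$, and $H_v$ is \eqref{1.1} with $\omega=v$. A word is \emph{admissible} if it is periodic and $v_n\in\cS_n$ for all $n$. Periods are always taken to be multiples of the period of $\cS$. Let $\Sigma_J=(\R\setminus\overline J)\times\Omega$, and let $H_v^J$ be the Dirichlet restriction of $H_v$ to $\Sigma_J^N$.

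\begin{lemma}\label{L4}
Fix $E$. There are an open ball $\cU\subset\ell^\infty(\Z)$ centred at an admissible word, and a tube $T=\{\diam s\le R_0\}$, such that
\begin{equation}\label{3.4}
\|\psi\|\le C\big(\|(H-E)\psi\|+\|1_T\psi\|\big),\qquad\psi\in\mathcal D(H),
\end{equation}
for $H=H_v$ and for $H=H_v^J$, whenever $v\in\cU$.
\end{lemma}

\begin{proof}
Let $r$ be a large multiple of the period of $\cS$, and $\ell=10Nr$. Choose $w_0,\dots,w_{\ell-1}$ independently, with $w_n$ uniform in $\cS_n$, and extend periodically. Let $\mathcal O$ be $\Sigma^N$ or one of the $2^N$ products of half-wires which make up $\Sigma_J^N$. Consider the boxes $\mathcal O\cap\Lambda_r(x)$ with $\diam x\ge3Nr$.

Suppose two consecutive points of $\{0,x_1,\dots,x_N\}$ are more than $2\ell$ apart. Move the particles beyond this gap by $\ell$ towards the origin. This preserves the condition on $\diam x$ and, up to translation, the operator in the box. So only the boxes with $|x|\le2N\ell$ matter. By Lemma \ref{L3} we can fix $w$ for which all the boxes satisfy \eqref{3.1}.

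With $f=(H-E)\psi$ and $v=w$, \eqref{2.2} gives, for $\diam x\ge3Nr$,
$$
\|\chi_x\psi\|\le C_r\|1_{\Lambda_{r+3}(x)}f\|+Cr^Ne^{-cr}\|1_{\Lambda_{r+3}(x)}\psi\|.
$$
Square, sum over $x$, and absorb the last term. This proves \eqref{3.4} for $v=w$. The inequality is stable under small bounded perturbations.
\end{proof}

\section{Periodic barriers}

Fix $E$ and $\cU$ as in Lemma \ref{L4}. In this section constants may also depend on the words chosen. Our aim is an admissible word $v$ with $E\notin\sigma(H_v)$.

Put $W=\sum_n\rho_n$, so that $1\le W\le C$. For $v\in\cU$ of period $p$, the operator
$$
A=W^{-1}(H_v-E)
$$
is selfadjoint in $L^2(\Sigma^N,W)$. Inner products below carry the weight $W$ and are antilinear in the first argument. Subtracting a constant $\lambda$ from $v$ replaces $A$ by $A-\lambda$.

The operator $A$ commutes with the translation of all particles by $p$. Let $\mathfrak h$ be the $L^2$ space of the slab $\{0\le s_1<p\}$. Identify a function $\psi$ with the sequence $\psi(n)\in\mathfrak h$ of its translated restrictions to the slabs $\{np\le s_1<(n+1)p\}$. Let $A(k)$ be the Floquet fibre, given by the condition $\psi(n+1)=e^{ik}\psi(n)$. After conjugation by $e^{iks_1/p}$, the $A(k)$ form a holomorphic family of type (B) in the sense of \cite{K}.

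Multiplying a quasi-periodic function by slowly varying cutoffs in $s_1$, we see that \eqref{3.4} holds in every fibre with real $k$. Since $T$ meets the slab in a bounded set, $0$ is not in the essential spectrum of $A(k)$. Near $0$, the spectrum of $A(k)$ thus consists locally of finitely many real analytic branches with analytic eigenvectors.

Call $v$ \emph{regular} if every branch has nonzero derivative wherever it vanishes. In that case the number of channels
$$
\nu(v)=\sum_{k\in\R/2\pi\Z}\dim\ker A(k)
$$
is finite. For any periodic $v\in\cU$, the word $v-\lambda$ is regular for all small $\lambda\ne0$. If $v$ is regular, then $\nu(v-\lambda)=\nu(v)$ for small $\lambda$. If $v$ is admissible, the set of $\lambda$ for which $v-\lambda$ is admissible has density one at $0$.

\emph{Choose a regular admissible word $v\in\cU$, with a period $p$, for which $\nu=\nu(v)$ is minimal.} The operator $W^{-1}(H_v^J-E)$ has only countably many eigenvalues. After a small admissible shift of $v$, we may therefore assume that
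\begin{equation}\label{4.1}
E\text{ is not an eigenvalue of }H_v^J.
\end{equation}

Let $k_1,\dots,k_\nu$ be the zeros of the branches, $\dot e_j$ the derivatives there, and $\epsilon_j=\sgn\dot e_j$. Normalize the corresponding eigenvectors $\phi_j\in\mathfrak h$ by $\|\phi_j\|^2=1/(2|\dot e_j|)$, and put $\psi_j(n)=e^{ik_jn}\phi_j$. The Hellmann--Feynman formula gives the flux
\begin{equation}\label{4.2}
\int_{0\le s_1<p}\im\big(\overline{\psi_j}\,\partial_{s_1}\psi_j\big)=\epsilon_jp/4\ne0.
\end{equation}

For $R>R_0$ let $F_R$ be a smooth function of the differences $s_i-s_j$. We require it to vanish for $\diam s\le R$, to equal $1$ for $\diam s\ge CR$, and to have first and second derivatives $O(1/R)$. Applying \eqref{3.4} to $F_R\phi_j$ gives $\|F_R\phi_j\|\le C/R$. Hence $(\diam s)|\phi_j|^2$ is integrable over the slab.

Let $\cW$ be the set of configurations with some $s_i$ within distance $3$ of $J$. Each configuration has a bounded number of translates in $\cW$, and $|s_1|\le C+\diam s$ on $\cW$. By periodicity,
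\begin{equation}\label{4.3}
\int_{|s_1|\le C+\diam s}|\psi_j|^2<\infty,\qquad\int_{\cW}\big((1+|s_1|)|\psi_j|^2+|\nabla\psi_j|^2\big)<\infty.
\end{equation}

The resolvent has simple poles at the $k_j$, and
\begin{equation}\label{4.4}
A(k)^{-1}=\Gamma(k)+\sum_j\epsilon_j\cot\frac{k-k_j}2\;\phi_j\phi_j^*.
\end{equation}
Here $\Gamma$ is $2\pi$-periodic, holomorphic near a strip $|\im k|\le\varepsilon$, and selfadjoint for real $k$. Its Fourier coefficients $\cG^\circ(n)=\frac1{2\pi}\int_0^{2\pi}e^{ikn}\Gamma(k)\,dk$ are $O(e^{-\varepsilon|n|})$. Define the Hermitian kernel
\begin{equation}\label{4.5}
\cG(n,n')=\cG^\circ(n-n')+i\sgn(n-n')\sum_j\epsilon_j\,\psi_j(n)\psi_j(n')^*.
\end{equation}
The same objects are defined for $A-\lambda$ when $\lambda$ is small. They depend continuously on $\lambda$, satisfy uniform bounds, and $k_j(\lambda)=k_j+\lambda/\dot e_j+O(\lambda^2)$.

\begin{lemma}\label{L5}
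Let $f\in L^2$ be supported in $\cW$. Then $A\cG f=f$ locally, and
\begin{equation}\label{4.6}
\Big\|\cG f-i\sgn(s_1)\sum_j\epsilon_j\langle\psi_j,f\rangle\psi_j\Big\|\le C\|f\|.
\end{equation}
If $\Xi\in\mathcal D(A)$ and $A\Xi=f$, then $\|\Xi\|\le C\|f\|$.
\end{lemma}

\begin{proof}
The kernel \eqref{4.5} is the average of the two integrals $\frac1{2\pi}\int e^{ik(n-n')}A(k)^{-1}dk$, taken over a period on the lines $\im k=\pm\varepsilon$. So $\cG$ is a left and a right inverse of $A$ on functions with bounded support in $s_1$. By \eqref{4.3}, $\cG f$ is the limit in $\ell^\infty(\Z;\mathfrak h)$ of $\cG$ applied to truncations of $f$. Hence $A\cG f=f$.

For $n\ne0$, the sum $\sum_{n'}\sgn(n-n')\langle\psi_j(n'),f(n')\rangle$ differs from $\sgn(n)\langle\psi_j,f\rangle$ by at most
$$
2\|f\|\Big(\sum_{|n'|\ge|n|}\|(1_\cW\psi_j)(n')\|^2\Big)^{1/2}.
$$
This is square summable in $n$ by \eqref{4.3}, and \eqref{4.6} follows.

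For the last claim, let $\theta_R=\theta(s_1/R)$, where $\theta\in C_c^\infty$ equals $1$ near $0$. Then $\theta_R\Xi=\cG\theta_Rf+\cG[A,\theta_R]\Xi$. The function $[A,\theta_R]\Xi$ has norm $O(R^{-1/2})$ in $\ell^1(\Z;\mathfrak h)$, and the kernel of $\cG$ is bounded. So $\Xi=\cG f$. The sum over $j$ in \eqref{4.6} is then both square summable and almost periodic in $n$. It must vanish, and \eqref{4.6} gives the bound.
\end{proof}

We now place a defect of strength $t$ at the site $0$. Put $b=(\rho_0/W)^{1/2}$ and $\gamma_j=b\psi_j\in L^2$. By \eqref{4.3} and \eqref{4.5}, $K=b\,\cG b$ is bounded and selfadjoint. The $\nu\times\nu$ matrix
$$
M(t)_{ij}=t\big\langle\gamma_i,(1+tK)^{-1}\gamma_j\big\rangle
$$
is holomorphic for $t$ small and for $t\notin\R$. It is Hermitian for small real $t$. The next lemma says that the defect does not reflect.

\begin{lemma}\label{L6}
If $\epsilon_i\ne\epsilon_j$, then $M(t)_{ij}=0$ for all $t\notin\R$.
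\end{lemma}

\begin{proof}
The real $t$ with $v_0+t\in\cS_0$ accumulate at $0$. By analyticity it suffices to treat those among them which are small. Fix such a $t$, write $M=M(t)$, and suppose the claim fails. Then the unitary matrix $\Theta=(1-iM)(1+iM)^{-1}$ is not block diagonal with respect to the signs $\epsilon_j$. Its block $\Theta_{--}$ on the indices with $\epsilon_j=-1$ therefore satisfies $|\det\Theta_{--}|<1$. We will construct a regular admissible word with fewer than $\nu$ channels.

\emph{Choice of the phases.} Let $\nu_+=\#\{j:\epsilon_j=1\}$, and set
$$
Z_\beta(\zeta)=\operatorname{diag}\big(e^{i\beta/|\dot e_j|}\zeta^{-\epsilon_j}\big),\qquad P_\beta(\zeta)=\zeta^{\nu_+}\det\big(1-Z_\beta(\zeta)\Theta\big).
$$
Then $P_\beta$ is a polynomial of degree at most $\nu$. For real $\beta$, the coefficient of $\zeta^\nu$ has modulus $|\det\Theta_{--}|$.

We use subharmonicity, as in Herman's method \cite{H}. Let $m(\beta)$ be the mean of $\log|P_\beta|$ over the unit circle. This function is subharmonic, is bounded above for $\im\beta\ge0$, and tends to $0$ as $\im\beta\to+\infty$. So $\sup_\R m\ge0$, and we can fix a real $\beta$ with $m(\beta)>\log|\det\Theta_{--}|$. Then $P_\beta\not\equiv0$, and
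\begin{equation}\label{4.7}
P_\beta\text{ has fewer than }\nu\text{ zeros on the unit circle, counted with multiplicity.}
\end{equation}
Indeed, $\nu$ such zeros would force $m(\beta)=\log|\det\Theta_{--}|$, by Jensen's formula.

\emph{A sparse array of defects.} Let $L\to\infty$ along a sequence with $e^{ik_jL}\to1$ for all $j$. Consider the words
$$
v^L=v+t\,1_{Lp\Z}-\lambda_L,\qquad L\lambda_L\to\beta.
$$
They lie in $\cU$. The admissible shifts have density one at $0$, and this set does not depend on $L$. For each $L$, the non-regular shifts are discrete. So we can choose $\lambda_L$ such that $v^L$ is admissible and regular.

The operator belonging to $v^L$ is $A-\lambda_L+tb_L^2$, where $b_L^2=W^{-1}\sum_m\rho_{mLp}$. We count its null solutions with $\Psi(n+L)=\zeta\Psi(n)$ and $|\zeta|=1$, identifying them with their restrictions to $-L/2<n\le L/2$. Until we let $L\to\infty$, the symbols $\psi_j$ and $\cG^\circ$ refer to $A-\lambda_L$. Put
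\begin{align*}
z_j&=\big(e^{ik_j(\lambda_L)L}/\zeta\big)^{\epsilon_j},\\
\cG_L(n,n')&=\sum_m\zeta^{-m}\cG^\circ(n-n'+mL)+i\sgn(n-n')\sum_j\epsilon_j\psi_j(n)\psi_j(n')^*.
\end{align*}

If all $z_j\ne1$, the inverse of $A-\lambda_L$ on this space has kernel $L^{-1}\sum_{e^{ikL}=\zeta}e^{ik(n-n')}(A(k)-\lambda_L)^{-1}$. We insert \eqref{4.4} and use the identity
$$
\frac1L\sum_{e^{i\alpha L}=e^{i\vartheta}}e^{i\alpha n}\cot\frac\alpha2=i\sgn n+\cot\frac\vartheta2\qquad(|n|<L).
$$
This shows that the inverse is $\cG_L+i\sum_j\frac{1+z_j}{1-z_j}\psi_j\psi_j^*$. So every solution of $(A-\lambda_L)\Psi=f$ has the form
\begin{equation}\label{4.8}
\Psi=\cG_Lf+\sum_jc_j\psi_j,\qquad(1-z_j)c_j=i(1+z_j)\langle\psi_j,f\rangle.
\end{equation}
This also holds if some $z_j=1$. In that case the corresponding $\psi_j$ span the kernel and are orthogonal to $f$. The inverse at nearby $\zeta$, applied to $f$, then converges to a particular solution.

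Set $K_L=b_L\cG_Lb_L$ and $(M_L)_{ij}=t\langle b_L\psi_i,(1+tK_L)^{-1}b_L\psi_j\rangle$. By periodicity, the norm of $b_L\psi_j$ on $-L/2<n\le L/2$ equals $\|b\psi_j\|$. So $K_L$ is holomorphic in the annulus $\frac12<|\zeta|<2$, with a bound independent of $L$ and $\beta$ once $L$ is large. We take $t$ small in terms of this bound.

Apply \eqref{4.8} with $f=-tb_L^2\Psi$. Then $b_L\Psi=(1+tK_L)^{-1}\sum_jc_jb_L\psi_j$, so $\Psi$ is a linear function of $c$. Moreover $\langle\psi_j,f\rangle=-(M_Lc)_j$, and therefore
$$
\big[1+iM_L-\operatorname{diag}(z_j)(1-iM_L)\big]c=0.
$$
Let $D_L(\zeta)$ be the determinant of this matrix. The order of a zero of $D_L$ is at least the dimension of the kernel. Hence $\nu(v^L)$ is at most the number of zeros of $D_L$ on the unit circle.

Now let $L\to\infty$, extending functions by zero. The vectors $b_L\psi_j$ converge to $\gamma_j$ on each slab, and their norms converge, so they converge in norm. Consequently $K_L\to K$ strongly, and $M_L\to M$ boundedly in the annulus. Also $\operatorname{diag}(z_j)\to Z_\beta(\zeta)$. By Vitali's theorem,
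$$
D_L(\zeta)\longrightarrow\det(1+iM)\,\zeta^{-\nu_+}P_\beta(\zeta)
$$
locally uniformly. By \eqref{4.7} and Hurwitz's theorem, $\nu(v^L)<\nu$ for large $L$. This contradicts the choice of $v$.
\end{proof}

\begin{lemma}\label{L7}
We have $\nu=0$. Hence the admissible word $v$ satisfies $E\notin\sigma(H_v)$.
\end{lemma}

\begin{proof}
Suppose $\nu>0$. Complex conjugation reverses the signs $\epsilon_j$, so we may assume $\epsilon_1=1$. We take $t=-i\tau$ with $\tau\to+\infty$, and write $H^\tau=H_v-i\tau\rho_0$.

\emph{The limit operator.} For large $C_0$ we claim that, in operator norm,
\begin{equation}\label{4.9}
\cR_\tau:=(H^\tau+C_0)^{-1}\longrightarrow\cR_\infty:=(H_v^J+C_0)^{-1}\oplus0.
\end{equation}
Consider first one particle and a real coupling. The operators $(-\Delta+\tau u+1)^{-1}$ decrease strongly to the Dirichlet resolvent on $\Sigma_J$, extended by zero. At $\tau=0$ the difference is compact, as one sees by separating the transverse modes. So the convergence is in norm. It passes to the semigroups, to their tensor powers, and back to the resolvents, and it survives the addition of a bounded potential. Thus $(H_v+\tau\rho_0+C_0)^{-1}\to\cR_\infty$ in norm.

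Next, put $X=(H_v+C_0)^{-1/2}$ and $Y=X\rho_0X\ge0$. Then $(H_v+t\rho_0+C_0)^{-1}=X(1+tY)^{-1}X$. Since $|1-i\tau y|^{-1}\le\sqrt2(1+\tau y)^{-1}$ for $y>0$, we obtain \eqref{4.9}.

It follows that \eqref{3.4} holds for $H^\tau$, uniformly in large $\tau$. To see this, let $f=(H^\tau-E)\psi$ and $\psi'=\cR_\infty(f+(C_0+E)\psi)$. Then $\|\psi-\psi'\|=o(1)(\|f\|+\|\psi\|)$, and $(H_v^J-E)\psi'=f+(C_0+E)(\psi-\psi')$ on $\Sigma_J^N$. Now apply \eqref{3.4} to $\psi'$.

\emph{A solution without reflected wave.} The matrix $M=M(-i\tau)$ has $\im M\le0$. So $c=(1+iM)^{-1}(1,0,\dots,0)$ exists, and $|c|\le1$. By Lemma \ref{L6}, both $c$ and $Mc$ are supported on the indices with $\epsilon_j=1$. Put
$$
h=(1+tK)^{-1}\sum_jc_j\gamma_j,\qquad\Psi=\sum_jc_j\psi_j-t\,\cG bh.
$$
Then $b\Psi=h$, so $(H^\tau-E)\Psi=0$ by Lemma \ref{L5}. By \eqref{4.6}, up to an $L^2$ function, $\Psi$ equals $\psi_1$ for $s_1<0$ and $\sum_jc'_j\psi_j$ for $s_1>0$. Here $c'=(1-iM)c=2c-(1,0,\dots,0)$ is bounded in $\tau$.

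Let $\theta_-$ be a product of smooth cutoffs in the variables $s_i$. It equals $1$ if all particles lie at distance at least $1$ to the left of $J$, and it vanishes unless all particles lie to the left of $J$. Define $\theta_+$ in the same way on the right. By \eqref{4.3} and Caccioppoli's inequality,
$$
\Xi_\tau=\Psi-\theta_-\psi_1-\theta_+\sum_jc_j'\psi_j
$$
belongs to $\mathcal D(H_v)$. Since $\theta_\pm\rho_0=0$,
$$
(H^\tau-E)\Xi_\tau=f_\tau:=-[H_v,\theta_-]\psi_1-[H_v,\theta_+]\sum_jc_j'\psi_j.
$$
The functions $f_\tau$ are supported in $\cW$ and bounded in $L^2$. Equivalently,
\begin{equation}\label{4.10}
\Xi_\tau=\cR_\tau\big(f_\tau+(C_0+E)\Xi_\tau\big).
\end{equation}

\emph{The functions $\Xi_\tau$ are bounded.} If not, we divide by $\|\Xi_\tau\|$ along a subsequence, so that $\|\Xi_\tau\|=1$ and $f_\tau\to0$. Taking the real part of the quadratic form shows that $\Xi_\tau$ is bounded in $H^1$. By \eqref{4.9}, \eqref{4.10} and \eqref{4.1}, every weak limit is zero. So $\Xi_\tau\to0$ in $L^2$ on bounded sets.

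Applying \eqref{3.4} for $H^\tau$ to $F_R\Xi_\tau$ gives $\limsup\|F_R\Xi_\tau\|\le C/R$. The set $\cW\cap\{F_R\ne1\}$ is bounded and $R$ is arbitrary, so $1_\cW\Xi_\tau\to0$. With $\eta$ a product of cutoffs in the $s_i$, each vanishing on $J$ and equal to $1$ at distance at least $1$ from $J$, we have
$$
(H_v-E)\eta\,\Xi_\tau=\eta f_\tau+[H_v,\eta]\Xi_\tau.
$$
The right side is supported in $\cW$, and it tends to $0$ by Caccioppoli's inequality. The last claim of Lemma \ref{L5} gives $\eta\,\Xi_\tau\to0$. Hence $\Xi_\tau\to0$, which contradicts the normalization.

\emph{Conclusion.} Let $\Xi$ be a weak limit of $\Xi_\tau$. By \eqref{4.9} and \eqref{4.10}, $\Xi\in\mathcal D(H_v^J)$. Moreover, $\Phi=\theta_-\psi_1+\Xi$ solves $(H_v-E)\Phi=0$, with Dirichlet conditions, in the region where all particles are to the left of $J$.

Test this equation against $\Phi$ times the piecewise linear function of $s_1$ which rises from $0$ at $-2R$ to $1$ at $-R$. The imaginary part gives
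$$
\frac1R\int_{-2R<s_1<-R}\im\big(\overline\Phi\,\partial_{s_1}\Phi\big)=0.
$$
Extend $\Phi$ by zero. On the range of integration, $\theta_-\ne1$ forces $\diam s\ge R-C$. So the squared $H^1$ norm of $\Phi-\psi_1$ there is $o(R)$. Letting $R\to\infty$, we find that $\psi_1$ has zero flux, contrary to \eqref{4.2}.

Thus $\nu=0$. Every $A(k)$ is then invertible, with inverse continuous in $k$. So $A$ is invertible.
\end{proof}

\section{Decay of the Green's function}

Write $\|X\|_q=(\E X^q)^{1/q}$. Say that a pair of cells $(x,y)$ \emph{spans} $L$ if
$$
\diam x\le L/8,\qquad\diam y\le L/8,\qquad\max y-\min x\ge L.
$$
Let $a(q,L)$ be the supremum of $\|g_\Lambda(x,y;E)\|_q$ over such pairs, all boxes, all $|E|\le E_*$ and all laws of the class.

\begin{lemma}\label{L8}
Let $\diam x\le L/8$ and $m\in\Z$. Let $\mathcal Z$ be a set of cells $z$ with $|z-x|\ge L/5$, each having a coordinate within distance $3$ of $m$. If $R\ge3$ and $1/(4\log R)\le q\le1/4$, then
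$$
\sum_{z\in\mathcal Z,\ \diam z>R}\big(\E\,g_\Lambda(x,z)^q\big)^{1/2}\le Ce^{-cR/\log R}.
$$
\end{lemma}

\begin{proof}
We have $\diam z\le\diam x+2|z-x|\le3|z-x|$. At most $Cr^N$ cells of $\mathcal Z$ have diameter $r$. Sum the bound \eqref{3.3}, with the roles of the two cells exchanged.
\end{proof}

The barriers now supply the initial estimate.

\begin{lemma}\label{L9}
We have $a(1/8,L)\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
By compactness, it suffices to consider energies near a given $E_0$. Lemma \ref{L7} provides an admissible word $v$ and $\delta>0$ such that
\begin{equation}\label{5.1}
\dist(E,\sigma(H_{\omega'}))\ge\delta\qquad\text{whenever }\|\omega'-v\|_\infty\le\delta\text{ and }|E-E_0|\le\delta.
\end{equation}
The sets $\cS_n'=\cS_n\cap[v_n-\delta,v_n+\delta]$ form a periodic sequence and have positive measure. Put $p_0=\min_n|\cS_n'|/(2D)$, and write
$$
f_n=p_0\,\frac{1_{\cS_n'}}{|\cS_n'|}+(1-p_0)f_n'.
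$$
We generate $\omega_n$ by first tossing an independent coin. With probability $p_0$ it shows heads, and $\omega_n$ is then uniform in $\cS_n'$. Otherwise $\omega_n$ has density $f_n'$. Given all the coins, the law of $\omega$ lies in one fixed class $\mathcal P(\cS',D')$. So Lemmas \ref{L1} and \ref{L8} hold conditionally, with constants independent of the coins.

Fix a large integer $R$. Let $(x,y)$ span $L$, with both cells meeting $\Lambda$. The interval $[\max x,\min y]$ has length at least $3L/4$. With probability tending to $1$ as $L\to\infty$, its middle third contains a point $m$ such that all coins in $[m-3R,m+3R]$ show heads. Condition on the coins and suppose that this is the case.

Use \eqref{2.2} with $H'=H_\Lambda$ and a cutoff in $s_1$ which drops from $1$ to $0$ on $[m,m+1]$. By Cauchy--Schwarz and Lemma \ref{L1}(ii),
\begin{equation}\label{5.2}
\E\,g_\Lambda(x,y)^{1/8}\le C\sum_{|z_1-m|\le1}\big(\E\,g_\Lambda(x,z)^{1/4}\big)^{1/2}.
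\end{equation}
The terms with $\diam z>R$ contribute at most $Ce^{-cR/\log R}$, by Lemma \ref{L8}.

If $\diam z\le R$, the box $\Lambda_R(z)$ lies in $\Lambda$ and sees only couplings from the run of heads. Let $\omega'$ equal $\omega$ on the run and $v$ elsewhere. Apply \eqref{2.2} at $z$ with $H'=H_{\omega'}$ and a cutoff adapted to $\Lambda_R(z)$. By \eqref{5.1} and the Combes--Thomas bound,
$$
g_\Lambda(z,x)\le Ce^{-cR}\sum_{|z'-z|\le R+3}g_\Lambda(z',x).
$$
By Lemma \ref{L1}(ii), these terms contribute at most $CR^Ce^{-cR}$ to \eqref{5.2}.

When there is no such run, we use Lemma \ref{L1}(ii) alone. Letting $L\to\infty$ and then $R\to\infty$ proves the lemma.
\end{proof}

It remains to rescale. We lower the exponent $q$ slightly at each step, which allows H\"older's inequality to separate the factors.

\begin{lemma}\label{L10}
The statement $(\mathrm L_N)$ holds.
\end{lemma}

\begin{proof}
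Fix an integer $r_0\ge5$ larger than the length of $J$. For $j\ge j_0$ put
$$
L_{j+1}=2L_j+2r_0+10,\qquad q_j=\frac1{2j},\qquad a_j=a(q_j,L_j).
$$
We choose $j_0$ and the integer $L_{j_0}\ge8\cdot2^{j_0}$ below. Note that $L_j\ge8\cdot2^j$.

Let $(x,y)$ span $L_{j+1}$, and write $q=q_{j+1}$. If $x$ or $y$ has diameter greater than $L_j/8$, then \eqref{3.3} gives $\E\,g_\Lambda(x,y)^q\le Ce^{-c2^j/j}$.

Otherwise set $m=\min x+L_j+r_0+5$, and
$$
\Lambda_-=\Lambda\cap\{\text{all }s_i<m-r_0\},\qquad\Lambda_+=\Lambda\cap\{\text{all }s_i>m+r_0\}.
$$
These boxes depend on disjoint sets of couplings. Apply \eqref{2.2} at $x$ with $\Lambda_-$ and then at $y$ with $\Lambda_+$, using product cutoffs. This gives
$$
g_\Lambda(x,y)\le C\sum_{z,z'}g_{\Lambda_-}(x,z)\,Y(z,z')\,g_{\Lambda_+}(z',y).
$$
Here $\max z\in[m-r_0-3,m-r_0]$ and $\min z'\in[m+r_0,m+r_0+3]$, and $Y(z,z')$ is a sum of a bounded number of entries of $g_\Lambda$. Since $1/q=1/q_j+2$, H\"older's inequality, independence and Lemma \ref{L1}(ii) yield
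$$
\E\,g_\Lambda(x,y)^q\le C\sum_z\|g_{\Lambda_-}(x,z)\|_{q_j}^q\ \sum_{z'}\|g_{\Lambda_+}(z',y)\|_{q_j}^q.
$$

In the first sum, at most $C2^{jN}$ cells have $\diam z\le2^j$, and for these the pair $(x,z)$ spans $L_j$. The other cells are covered by Lemma \ref{L8} with $R=2^j$, because $q/q_j\ge1/2$. The second sum is treated in the same way. Altogether,
$$
a_{j+1}^q\le C\big(2^{jN}a_j^q+e^{-c2^j/j}\big)^2+Ce^{-c2^j/j}.
$$
Raising this to the power $1/q=2j+2$, we get
\begin{equation}\label{5.3}
a_{j+1}\le e^{C_1j^2}\max\big(a_j^2,e^{-c_12^j}\big),
\end{equation}
with $c_1,C_1$ independent of $j_0$ and $L_{j_0}$.

If $j_0\ge5$ is large in terms of $c_1$ and $C_1$, then \eqref{5.3} carries the bound
$$
a_j\le\exp\big(-\tfrac14c_12^j-2C_1j^2\big)
$$
from $j$ to $j+1$. Since $a_{j_0}\le a(1/8,L_{j_0})$, Lemma \ref{L9} gives this bound at $j=j_0$ once $L_{j_0}$ is large. Thus $a_j\le e^{-cL_j}$ for all $j\ge j_0$. As $q_j\ge c/\log L_j$, Markov's inequality shows that the event $g_\Lambda(x,y)>e^{-cL_j/2}$ is negligible at scale $L_j$, for every pair which spans $L_j$.

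Finally, let $|x-y|\ge r$ with $L_j\le r<L_{j+1}$. If one of the two diameters exceeds $L_j/8$, use \eqref{3.2}. Otherwise $(x,y)$ or $(y,x)$ spans $L_j$.
\end{proof}

The induction is complete, so $(\mathrm L_N)$ holds for every $N$. Let $d_H(x,y)$ denote the Hausdorff distance between the sets $\{x_1,\dots,x_N\}$ and $\{y_1,\dots,y_N\}$, and put
$$
Q(x,y)=\sup\big\{\|\chi_xF(H_\omega)\chi_y\|:\ F\text{ Borel},\ |F|\le1_{(-\infty,E_*)}\big\}.
$$

\begin{theorem}\label{T}
Let $H_\omega$ be the operator \eqref{1.1}, with any $N\ge1$. For every $E_*$ there are $c,C>0$ such that
\begin{equation}\label{5.4}
\PP\big[Q(x,y)>e^{-cr}\big]\le Ce^{-cr/\log r}\qquad\text{whenever }d_H(x,y)\ge r\ge3.
\end{equation}
Almost surely, $H_\omega$ has pure point spectrum and an orthonormal basis of eigenfunctions, each satisfying $\|\chi_y\psi\|\le C_\psi e^{-c|y|}$. Here $c>0$ is deterministic and depends on $\psi$ only through an upper bound for its eigenvalue. Moreover, for all $x$, $E_*$ and $\alpha>0$,
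\begin{equation}\label{5.5}
\E\sup_{t\in\R}\big\|\,|s|^\alpha e^{-itH_\omega}1_{(-\infty,E_*)}(H_\omega)\chi_x\big\|<\infty.
\end{equation}
\end{theorem}

\begin{proof}
Let $r$ be large and $r'=[r/4]$. Exchanging $x$ and $y$ if necessary, some $x_i$ is at distance at least $4r'$ from all $y_j$. The couplings which cover $(x_i-r',x_i+r')$ then do not enter $H_{\Lambda_{r'}(y)}$. Condition on the other couplings, and apply Lemma \ref{L1}(i) to $\Lambda_{r'}(x)$ at each of the $O(r^N)$ eigenvalues of $H_{\Lambda_{r'}(y)}$ below $E_*+1$. Outside a negligible event, every $E\le E_*$ is then at distance at least $\kappa$ from one of the two spectra, with $\kappa$ as in Lemma \ref{L2}. We also discard the exceptional events of that lemma for both boxes, taken from the centre to the cells near the boundary.

Let $\mathcal Y=\Lambda_{r'+3}(x)\cup\Lambda_{r'+3}(y)$, and let $\Lambda\supset\mathcal Y$ be a box. For an eigenfunction $\psi$ of $H_\Lambda$ with eigenvalue at most $E_*$, apply \eqref{2.2} in whichever of the two small boxes is non-resonant. This gives
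$$
\|\chi_x\psi\|\,\|\chi_y\psi\|\le Cr^Ne^{-cr}\|1_{\mathcal Y}\psi\|^2.
$$
Sum over an orthonormal family of such eigenfunctions and use \eqref{2.1}. We obtain $\|\chi_xF(H_\Lambda)\chi_y\|\le Cr^{2N}e^{-cr}$ whenever $|F|\le1_{(-\infty,E_*)}$.

The exceptional event does not depend on $\Lambda$. By strong resolvent convergence, the bound passes to $H_\omega$ for continuous $F$. It then holds for Borel $F$, by regularity of the spectral measures. This proves \eqref{5.4}.

Since $Q\le1$ and $d_H(x,y)\ge|x-y|-\diam x$, summing \eqref{5.4} over $y$ gives \eqref{5.5}. By Borel--Cantelli, almost surely
$$
Q(x,y)\le C_{\omega,x}e^{-c|y|}\qquad\text{for all }x,y.
$$
So every vector $1_{(-\infty,E_*)}(H_\omega)\chi_x\varphi$ has a relatively compact orbit under $e^{-itH_\omega}$, and hence lies in the pure point subspace. As $x$, $\varphi$ and $E_*\in\mathbb N$ vary, these vectors span a dense subspace.

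Finally, take $F=1_{\{E\}}$ with $E<E_*$. The vectors $F(H_\omega)\chi_x\varphi$ decay at rate $c$ and span a dense subspace of the eigenspace. The Gram--Schmidt process preserves this decay.
\end{proof}

Taking $\cS_n=(w_n-\delta,w_n+\delta)$ in Lemma \ref{L7}, we also obtain a deterministic statement.

\begin{corollary}
For every $N$, every periodic word $w$, every $E\in\R$ and every $\delta>0$, there is a periodic word $v$ with $\|v-w\|_\infty<\delta$ such that $E$ lies outside the spectrum of the $N$-particle operator $H_v$.
\end{corollary}

\end{document}
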